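# A dimension-free Gaussian coupling, and Yurinskii's inequality without higher moment matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sum of independent random vectors of Euclidean length at most $M$ can be coupled with a Gaussian vector of the same mean and covariance so that every one-dimensional projection of the error is sub-exponential at scale $M$. The constant is universal. We deduce that the higher-order Yurinskii bound of Cattaneo, Masini and Underwood holds, in a stronger form, without matching any moment beyond the second. We also obtain the optimal exponent for the strong approximation of VC-type empirical processes, and a polylogarithmic error for the empirical distribution function in every dimension.

## 1. Background and results

Let $X_1,\dots,X_n$ be independent random vectors in $\mathbb R^d$, let $S=\sum_iX_i$, and let $G$ be Gaussian with the mean and covariance of $S$. We write $|x|_p$ for the $\ell_p$ norm, $|x|$ for the Euclidean or Hilbert–Schmidt norm, and $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm. Constants $C,c$ depend only on their subscripts unless stated otherwise.

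### Previous results

Let $T=\sum_iY_i$ be a second sum of independent vectors. Put $\psi=\sqrt p\,d^{1/p}$ for $p<\infty$ and $\psi=\sqrt{2\log 2d}$ for $p=\infty$. With $\phi(t)=\psi+t\,d^{(1/p-1/2)_+}$, a standard Gaussian $Z$ satisfies $\mathbb P(|Z|_p>\phi(t))\le e^{-t^2/2}$. For an integer $k$ and $\gamma\in(0,1]$ let
$$B_X=\sum_i\mathbb E|X_i|^k|X_i|_p^\gamma .$$
Extending Yurinskii [Y], Cattaneo, Masini and Underwood [CMU, Theorem 2.1] construct, for each $t,\eta>0$, a coupling with
$$\mathbb P(|S-T|_p>3\eta)\le 2e^{-t^2/2}+\frac{(B_X+B_Y)\phi(t)^k}{\sqrt{k!}\,\eta^{k+\gamma}}+\Delta\Big(\frac{\phi(t)}\eta\Big)+\Gamma_\eta\Big(\frac{\phi(t)}\eta\Big).\tag{1}$$
Here $\Delta$ measures the averaged moment discrepancies of all orders up to $k$, and $\Gamma_\eta$ accounts for the individual ones. For $k\ge3$, making them vanish generally rules out a Gaussian target.

For Gaussian targets and $|X_i|\le M$, the strongest general results known to us are the following.

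- Zaitsev [Z1] obtained an error of order $Md^2\log 2d$.
- Improving [Zh, EMZ], Fang, Su, Wang and Wang [FSWW] obtained $\||S-G|\|_2\le4M\sqrt d$ and its $L^q$ analogues. This is optimal for the Euclidean norm.
- Ruan [Ru] found one coupling with $L^2$ error $O(M)$ in each coordinate of an eigenbasis of the covariance.
- Fang, Koike and Su [FKS] gave $\ell_p$ bounds that either involve the smallest covariance eigenvalue or have the classical Yurinskii rate.

Control of all projections was known for log-concave summands [FK], and exponential moment bounds at scale $M$ were known for $d=1$ [Ri, Z2].

### New results

**Theorem 1.** If the $X_i$ are centered and $|X_i|\le M$, there is a single coupling such that
$$\|\langle u,S-G\rangle\|_q\le CqM|u|\qquad\text{for all }u\in\mathbb R^d,\ q\ge1 .$$

If $N$ variables satisfy $\|\theta_j\|_q\le bq$ for all $q\ge 1$, then $\|\max_j|\theta_j|\|_q\le eb(q+\log N)$. The same coupling therefore gives
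$$\||S-G|_p\|_q\le CM(p+q)d^{1/p},\qquad \||S-G|_\infty\|_q\le CM(q+\log d).\tag{2}$$
For example, when $|X_i|_\infty\le1$, the $\ell_\infty$ errors divided by $\sqrt n$ compare as follows.

| Source | Moments matched | Rate |
|---|---|---|
| [FKS] | 2 | $n^{-1/6}(d\log 2d)^{1/3}$ |
| [FSWW] | 2 | $d/\sqrt n$ |
| [CMU] | $k$ | $n^{-1/2+1/(k+1)}(d\log 2d)^{k/(2k+2)}$ |
| Theorem 1 | 2 | $\sqrt{d/n}\,\log 2d$ |

The range of Gaussian coupling thus grows from $d^2=o(n)$ to $d\log^2d=o(n)$.

**Theorem 2.** Let $r=k+\gamma$, where $k\ge2$ is an integer and $\gamma\in(0,1]$. Suppose that the $X_i$ have finite $r$th moments.

(a) For $2\le p<\infty$ there is a coupling with
$$\mathbb E|S-G|_p^r\le C_r\,p^{r-1}d^{(r-2)/p}\sum_i\mathbb E|X_i|^{r-2}|X_i|_p^2 .$$
For $p=\infty$ this holds with $(\log 2d)^{r-1}$ in place of $p^{r-1}d^{(r-2)/p}$.

(b) For $1\le p\le\infty$ there is a coupling with $\mathbb E|S-G|_p^r\le C_{r,p}\,\psi^kB_X$.

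**Corollary 3.** Let $k\ge2$ and
$$\Delta^\circ(s)=\tfrac12\Big(s^2|\mathbb ES-\mathbb ET|^2+\tfrac12s^4|\operatorname{Cov}S-\operatorname{Cov}T|^2\Big)^{1/2}.$$
For all $p\in[1,\infty]$ and $t,\eta>0$ there is a coupling with
$$\mathbb P(|S-T|_p>3\eta)\le2e^{-t^2/2}+\Delta^\circ\Big(\frac{\phi(t)}\eta\Big)+C_{r,p}\frac{(B_X+B_Y)\psi^k}{\eta^{k+\gamma}}.$$
For $2\le p<\infty$ the last term may be multiplied by $d^{-(2-\gamma)/p}$. If $S$ and $T$ have the same mean and covariance, the first two terms may be omitted, and one coupling serves for all $\eta$.

When $\mathbb EX_i=\mathbb EY_i$ for each $i$, the function $\Delta^\circ$ is exactly $\Delta$ with all terms of order at least three deleted. So, compared with (1), the higher discrepancies and $\Gamma_\eta$ disappear, and the power of $d$ improves for $2\le p<\infty$. Our constants are not explicit, and we do not treat $k\le1$. The case $p=2$ of Theorem 2(a) can also be deduced from [FSWW] by truncation.

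Next let $\xi_1,\dots,\xi_n$ be independent with arbitrary laws, where $n\ge3$. Let $\mathcal F$ be a countable class of measurable functions with $|f|\le1$. Put $S(f)=\sum_i(f(\xi_i)-\mathbb Ef(\xi_i))$, and let $G(f)$ be the centered Gaussian process with the same covariance.

**Theorem 4.** (a) Suppose that for every probability $Q$ and every $\varepsilon\in(0,1]$, the class $\mathcal F$ has an $\varepsilon$-net in $L^2(Q)$ of size at most $a\varepsilon^{-v}$, where $v>0$. Then there is a coupling with
$$\mathbb E\sup_{f}|S(f)-G(f)|\le C_{a,v}\begin{cases}\log n,&v<2,\\ (\log n)^2,&v=2,\\ n^{1/2-1/v}(\log n)^{1/2+1/v},&v>2.\end{cases}$$

(b) If $\mathcal F$ consists of the indicators of $\{x\in\mathbb R^D:x\le t\}$, $t\in\mathbb Q^D$, there is a coupling with
$$\mathbb E\sup_f|S(f)-G(f)|\le C_D(\log n)^{D+1}.$$

After division by $\sqrt n$, the exponent in (a) is $1/\max(v,2)$. Earlier exponents were $1/(2+5v)$ [BM] and, with $k$ matched moments, $(k-1)/(2k+2+vk)$ [CMU]. The latter is below $1/(2+v)$ for every $k$.

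In (b), for $D\ge3$, the previous errors were polynomial in $n$. Up to logarithms they were $n^{1/2-1/(2D)}$ for the uniform law [M] and $n^{1/3}$ for general i.i.d. samples [DMR]. Beck [Be] proved a lower bound of order $(\log n)^{(D-1)/2}$. For the uniform law and $D\le2$, the classical bounds [KMT, CL] are better than (b) by one logarithm.

Section 8 shows that (2), the power of $d$ in Theorem 2(a), and the power of $n$ in Theorem 4(a) are sharp.

**Method.** We split the summands into blocks whose covariances decrease geometrically. Half of the covariance of each block is converted into a Gaussian, which is then used to smooth the next larger block. Hypercontractivity decouples the errors of the successive conversions, so their number does not enter the bound.

## 2. Tools

We glue couplings along common marginals without comment, and we use four known results.

**(T1) The Marcus–Spielman–Srivastava theorem.** Let $A_i$ be finitely many independent, finitely valued, positive semidefinite matrices with $\sum\mathbb EA_i\preceq I$ and $\mathbb E\operatorname{tr}A_i\le\varepsilon$. Then $\sum A_i\preceq(1+\sqrt\varepsilon)^2I$ with positive probability. The rank-one case is [MSS]. The general case is due to Cohen and to Brändén; see [Bw, Theorem 2.1].

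**(T2) Pinelis's inequality** [P, Theorem 4.1]. For independent centered vectors $\theta_i$ and $2\le p,q<\infty$,
$$\Big\|\big|\sum\theta_i\big|_p\Big\|_q\le C\sqrt{pq}\Big(\sum\mathbb E|\theta_i|_p^2\Big)^{1/2}+Cq\big\|\max_i|\theta_i|_p\big\|_q .$$

**(T3) Gaussian hypercontractivity** [N]. Define the Hermite tensors by $e^{\langle a,z\rangle-|a|^2/2}=\sum_m\langle a^{\otimes m},H_m(z)\rangle/m!$. For symmetric $\Theta$, standard Gaussian $Z$ and $q\ge2$,
$$\|\langle\Theta,H_m(Z)\rangle\|_q\le q^{m/2}\sqrt{m!}\,|\Theta|.$$
Also, if $Z,N$ are independent Gaussian vectors with $\operatorname{Cov}Z\preceq\rho^2\operatorname{Cov}(Z+N)$, then
$$\|\mathbb E[g(Z+N)\mid Z]\|_2\le\|g(Z+N)\|_{1+\rho^2}.$$
This follows from the scalar case by simultaneous diagonalization and tensorization.

**(T4) The superposition principle** [AGS, Theorem 8.2.1]. Suppose that weakly continuous laws $(\mu_s)_{s\in[0,1]}$ solve $\partial_s\mu_s+\operatorname{div}(b_s\mu_s)=0$, with $b$ Borel and $\iint|b_s|^2d\mu_s\,ds<\infty$. Then there is a random absolutely continuous curve $\omega$ with $\omega_s\sim\mu_s$ for all $s$ and $\dot\omega_s=b_s(\omega_s)$ for almost all $s$.

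## 3. Coupling in the presence of a Gaussian component

**Lemma 5.** Let $\Gamma\succeq I$. Let $V_0=N_0+\sum X_i$ and $V_1=N_1+\sum Y_i$ each be a sum of independent centered vectors. Assume that $|X_i|,|Y_i|\le2$, that $N_0,N_1$ are Gaussian with covariances $\Gamma_0,\Gamma_1\succeq\Gamma$, and that $\operatorname{Cov}V_0=\operatorname{Cov}V_1\preceq13\Gamma$. There is one coupling such that, for all $u$:

1. $\|\langle u,V_0-V_1\rangle\|_q\le Cq|u|$ for all $q\ge1$.
2. If $\mathbb EX_i^{\otimes3}=\mathbb EY_i^{\otimes3}$ for all $i$, then $\|\langle u,V_0-V_1\rangle\|_4^2\le C\langle u,\Gamma^{-1/2}u\rangle$.

We expand a velocity field in Hermite tensors, as in Bonis [Bo], and bound tensor means by Bessel's inequality, as in [FSWW]. The field is chosen to be block triangular, in the spirit of the Knothe–Rosenblatt map.

**Proof.** Let $\Pi_l$, $l\ge0$, be the spectral projection of $\Gamma$ on $[4^l,4^{l+1})$. For a vector $x$ write $x_l=\Pi_lx$, and define $\Pi_{>l}$, $x_{>l}$ and $x_{<l}$ by summation.

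*Step 1: interpolation.* Let $W_i$ have law $(1-s)\mathcal L(X_i)+s\mathcal L(Y_i)$. Let $Z$ be standard Gaussian and $\tilde N_s\sim N(0,(1-s)\Gamma_0+s\Gamma_1-\Gamma)$. Take all of $X_i,Y_i,W_i,Z,\tilde N_s$ independent, and set
$$V_s=\Gamma^{1/2}Z+\tilde N_s+\sum_iW_i .$$
For $f\in C_c^\infty$,
$$\frac d{ds}\mathbb Ef(V_s)=\sum_i\mathbb E\big[f(V_s+Y_i-W_i)-f(V_s+X_i-W_i)\big]+\tfrac12\langle\Gamma_1-\Gamma_0,\mathbb E\nabla^2f(V_s)\rangle .$$
Put $\mathcal R(v,x)=f(v+x)-f(v)-\langle\nabla f(v),x\rangle-\frac12\langle\nabla^2f(v)x,x\rangle$. Expand about $V_s$ and average over $X_i,Y_i$. The linear terms vanish. The quadratic terms cancel the last term above, because $\sum_i(\operatorname{Cov}Y_i-\operatorname{Cov}X_i)=\Gamma_0-\Gamma_1$. Hence
$$\frac d{ds}\mathbb Ef(V_s)=\sum_i\mathbb E\big[\mathcal R(V_s,Y_i-W_i)-\mathcal R(V_s,X_i-W_i)\big].\tag{3}$$

*Step 2: the velocity field.* Define
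$$\mathcal E(a)=e^{\langle a,Z\rangle-|a|^2/2}-1-\langle a,Z\rangle,\qquad a_{l,t}(x)=\Gamma^{-1/2}(x_{>l}+tx_l),$$
$$\Psi(x)=\sum_lx_l\int_0^1\mathcal E(a_{l,t}(x))\,dt,\qquad \beta_s=\sum_i\big[\Psi(Y_i-W_i)-\Psi(X_i-W_i)\big].$$
A Gaussian shift and an integration by parts give
$$\mathbb E_Z[\nabla f(V_s)\,\mathcal E(\Gamma^{-1/2}y)]=\mathbb E_Z\nabla_y\mathcal R(V_s,y).$$
The segments $t\mapsto x_{>l}+tx_l$ form a polygonal path from $0$ to $x$. Integrating along it gives $\mathbb E_Z\langle\nabla f(V_s),\Psi(x)\rangle=\mathbb E_Z\mathcal R(V_s,x)$.

Thus (3) is the continuity equation with velocity $b_s(v)=\mathbb E[\beta_s\mid V_s=v]$. A jointly Borel version is obtained by taking $s$ uniform and conditioning on $(s,V_s)$. It is square integrable because the arguments of $\Psi$ are bounded. By (T4) and the inequalities of Minkowski and Jensen, there is one coupling such that, for all $u$ and $q$,
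$$\|\langle u,V_0-V_1\rangle\|_q\le\sup_s\|\langle u,\beta_s\rangle\|_q.\tag{4}$$

*Step 3: Hermite coefficients.* Fix $s$, $u$ and $q\ge2$, and put
$$\tau_m(x)=\sum_l\langle u_l,x\rangle\int_0^1a_{l,t}(x)^{\otimes m}dt,\qquad\Theta_m=\sum_i\big[\tau_m(Y_i-W_i)-\tau_m(X_i-W_i)\big].$$
Then $\langle u,\beta_s\rangle=\sum_{m\ge2}\langle\Theta_m,H_m(Z)\rangle/m!$, and the $\Theta_m$ are independent of $Z$. By (T3),
$$\|\langle u,\beta_s\rangle\|_q\le\sum_{m\ge2}\frac{q^{m/2}}{\sqrt{m!}}\,\||\Theta_m|\|_q.\tag{5}$$

Let $(D_i)$ be either $(X_i-W_i)$ or $(Y_i-W_i)$. Then
$$|D_i|\le4,\qquad|a_{l,t}(D_i)|\le4\cdot2^{-l},\qquad\sum_i\mathbb ED_iD_i^{\mathsf T}\preceq26\Gamma .$$
In particular $\sum_i\mathbb E\langle u_l,D_i\rangle^2\le C4^l|u_l|^2$. With $\sigma_m=\sum_l2^{-lm}|u_l|$, the triangle inequality gives
$$|\tau_m(D_i)|\le4^{m+1}\sigma_m,\qquad\Big(\sum_i\mathbb E|\tau_m(D_i)|^2\Big)^{1/2}\le C4^m\sigma_{m-1}.$$
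By (T2) with $p=2$,
$$\||\Theta_m|\|_q\le|\mathbb E\Theta_m|+C4^m(\sqrt q\,\sigma_{m-1}+q\,\sigma_m).\tag{6}$$

For any random tensors $h_i$ and any fixed linear contraction $A$, we have Bessel's inequality
$$\Big|\sum_i\mathbb E\,h_i\otimes A\Gamma^{-1/2}D_i\Big|^2\le26\sum_i\mathbb E|h_i|^2.\tag{7}$$
For scalar $h_i$, test against a unit vector and use Cauchy–Schwarz. The general case follows by summing over the coordinates of $h_i$. Apply (7) for each $l,t$ with $A=\Pi_{>l}+t\Pi_l$ and $h_i=\langle u_l,D_i\rangle a_{l,t}(D_i)^{\otimes(m-1)}$. This gives
$$|\mathbb E\Theta_m|\le C4^m\sigma_{m-2}.\tag{8}$$

For $m=2$ we need a better bound. Writing $a=\Gamma^{-1/2}x$, we have
$$(\Pi_j\otimes\Pi_j)\tau_2(x)=\langle u_{<j}+\tfrac13u_j,x\rangle\,a_j\otimes a_j,$$
$$(\Pi_j\otimes\Pi_{>j})\tau_2(x)=\langle u_{<j}+\tfrac12u_j,x\rangle\,a_j\otimes a_{>j}.$$
Use (7) on the second tensor factor and $|a_j|\le4\cdot2^{-j}$ on the first. The corresponding blocks of $\sum_i\mathbb E\tau_2(D_i)$ then have squared norm at most $C4^{-j}\sum_{l\le j}4^l|u_l|^2$. Summing over $j$ and using symmetry yields
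$$|\mathbb E\Theta_2|\le C|u|.\tag{9}$$

*Step 4: assertion 1.* It suffices to consider $q\ge2$ and, by splitting $u$, the following two cases.

Suppose that $u$ lies in the blocks with $4^l\ge q$. Then $\sigma_m\le2q^{-m/2}|u|$ for $m\ge1$. By (6), (8) and (9), we get $\||\Theta_m|\|_q\le C4^mq^{1-m/2}|u|$ for all $m\ge2$. Now (4) and (5) give the bound $Cq|u|\sum_m4^m/\sqrt{m!}$.

Suppose that $u$ lies in the blocks with $4^l<q$. Then $\langle u,\Gamma u\rangle\le4q|u|^2$. By (T2) and the Gaussian moment bound, each of $\langle u,V_0\rangle$ and $\langle u,V_1\rangle$ has $L^q$ norm at most $Cq|u|$. The assertion then holds for any coupling.

*Step 5: assertion 2.* The map $\tau_2$ is a homogeneous cubic polynomial. Independence and centering give $\mathbb E(Y_i-W_i)^{\otimes3}=\mathbb E(X_i-W_i)^{\otimes3}$, so $\mathbb E\Theta_2=0$. Hence (6) and (8) give $\||\Theta_m|\|_4\le C4^m\sigma_1$ for all $m\ge2$. We conclude by (4), (5) and
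$$\sigma_1^2\le2\sum_l2^{-l}|u_l|^2\le4\langle u,\Gamma^{-1/2}u\rangle.\qquad\square$$

## 4. A geometric partition of the summands

Fix $K=2000$. We first derive a two-sided form of (T1) by the iterated halving familiar from discrepancy theory.

**Lemma 6.** For each $i$, let $A_i$ be uniformly distributed on a list of $2^{m_0}$ positive semidefinite matrices of trace at most $1/K$. If $\sum\mathbb EA_i\preceq I$, one can choose a matrix from each list so that their sum is within $1/2$ of $\sum\mathbb EA_i$ in operator norm.

**Proof.** Suppose that the current lists have length $2^m\ge2$ and that the sum $H$ of their averages satisfies $H\preceq2I$. Split each list into pairs. To each pair $\{A,A'\}$ attach an independent matrix equal to $2^{-m}(A\oplus A')$ or $2^{-m}(A'\oplus A)$ with equal probabilities. The traces are at most $\varepsilon_m=2^{1-m}/K$, and the expectations sum to $\frac12(H\oplus H)$.

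Add deterministic positive semidefinite matrices, each of trace at most $\varepsilon_m$, with sum $I-\frac12(H\oplus H)$. By (T1), the lists can be halved so that the two new sums of averages $H',H''$ satisfy
$$H'-H\preceq6\sqrt{\varepsilon_m}\,I,\qquad H''-H\preceq6\sqrt{\varepsilon_m}\,I .$$
Since $H'+H''=2H$, we get $\|H'-H\|_{\rm op}\le6\sqrt{\varepsilon_m}$. Keep the first halves and repeat. The total change is at most $6\sum_{m\ge1}\sqrt{\varepsilon_m}<21/\sqrt K<1/2$. In particular the condition $H\preceq2I$ persists. $\square$

Now let the $X_i$ be centered with $|X_i|\le1$, and put $\Sigma_i=\operatorname{Cov}X_i$ and $\Sigma=\sum\Sigma_i$. For $j\ge1$ let $P_j$ be the spectral projection of $\Sigma$ on $[2^jK,\infty)$. Set
$$Q_j=I-P_j,\qquad \Lambda_j=2^{-j}\Sigma P_j .$$
Choose $J\ge2$ with $P_J=0$. Negative powers of a matrix are taken on its range.

**Lemma 7.** There is a partition $\mathcal B_1,\dots,\mathcal B_J$ of $\{1,\dots,n\}$ such that, with $\Omega_j=\sum_{i\in\mathcal B_j}P_j\Sigma_iP_j$,
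$$\tfrac12\Lambda_j\preceq\Omega_j\preceq\tfrac32\Lambda_j\quad(1\le j\le J),\qquad\sum_j\sum_{i\in\mathcal B_j}Q_j\Sigma_iQ_j\preceq3KI.\tag{10}$$

**Proof.** Give $i$ the label $j$ with probability $p_j=2^{-j}$ for $j<J$, and $p_J=2^{1-J}$. This is the uniform law on a list of $2^{J-1}$ labels. When $i$ has label $j$, let $A_i$ be the block diagonal matrix on $\big(\bigoplus_{l\le J}\operatorname{ran}P_l\big)\oplus\mathbb R^d$ with

- $\Lambda_j^{-1/2}P_j\Sigma_iP_j\Lambda_j^{-1/2}$ in block $j$,
- $Q_j\Sigma_iQ_j/(2K)$ in the last block,

and zero elsewhere. Then $\operatorname{tr}A_i\le\operatorname{tr}\Sigma_i/K\le1/K$.

Block $j$ of $\sum\mathbb EA_i$ is the identity, and the last block is $\sum_jp_j\Sigma Q_j/(2K)$. For an eigenvalue $\lambda$ of $\Sigma$, let $j_0\ge1$ be the first index with $\lambda<2^{j_0}K$. The corresponding eigenvalue of the last block is $2^{1-j_0}\lambda/(2K)<1$. Hence Lemma 6 applies, and the chosen labels satisfy (10). $\square$

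## 5. Proof of Theorem 1

Take $M=1$ and use the partition of Lemma 7. Write $U\approx U'$ if the two laws have a coupling with $\|\langle u,U-U'\rangle\|_q\le Cq|u|$ for all $u,q$. By gluing, a bounded number of such relations may be chained.

Let the $\zeta_i$ be independent of each other and of the $X_i$, with $\zeta_i=2$ with probability $1/8$ and $\zeta_i=0$ otherwise. Then $\mathbb E\zeta_i^2=\frac12$ and $\mathbb E\zeta_i^3=1$. (Multipliers that keep third moments and make room for a Gaussian component are also used in [CMU], following Zhilova.) For $1\le j<J$ consider the laws
$$S_j\overset{\mathcal L}=\sum_{i\in\mathcal B_j}P_jX_i,\qquad R_j\overset{\mathcal L}=\sum_{i\in\mathcal B_j}\zeta_iP_jX_i,\qquad Z_j\sim N(0,\tfrac12\Omega_j),$$
$$\nu_j\sim N(0,K(P_j-P_{j+1})),\qquad N_j\sim N(0,\Gamma_j),\qquad\Gamma_j=\tfrac12\Omega_{j+1}+K(P_j-P_{j+1}).$$
Put $Z_J=0$. We have $\Lambda_{j+1}=\frac12\Lambda_jP_{j+1}$, and $\Lambda_j\preceq2KI$ on the range of $P_j-P_{j+1}$. So (10) gives
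$$\Gamma_j\succeq\tfrac18\Lambda_j\succeq P_j,\qquad\Omega_j\preceq12\Gamma_j.\tag{11}$$

*Step 1: a chain of couplings.* Consider the two sums of independent terms
$$(Z_{j+1}+\nu_j)+S_j\qquad\text{and}\qquad(Z_j+N_j)+R_j .$$
Both have covariance $\Gamma_j+\Omega_j$, and their non-Gaussian summands have matching third moments. By (11), Lemma 5 applies on $\operatorname{ran}P_j$ with $\Gamma=\Gamma_j$. It gives a coupling $\pi_j$ satisfying both of its assertions.

Start with mutually independent $Z_1$, $(N_j)$, $(R_j)$ and uniform variables $(U_j)$. For $j=1,\dots,J-1$ in turn, define $(Z_{j+1},\nu_j,S_j)$ as a measurable function of $(Z_j+N_j+R_j,\,U_j)$. By disintegration, we can choose this function so that the three outputs are independent with the stated laws, and their sum is coupled with $Z_j+N_j+R_j$ according to $\pi_j$.

By induction, the input of stage $j$ is independent of $(\nu_l,S_l)_{l<j}$, and hence so is its output. Therefore all the $\nu_j$ and $S_j$ are independent. Put
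$$\delta_j=Z_{j+1}+\nu_j+S_j-(Z_j+N_j+R_j).$$
These errors are centered, and they telescope:
$$\sum_j\delta_j=\sum_j(S_j+\nu_j)-V,\qquad V=Z_1+\sum_j(N_j+R_j).\tag{12}$$

*Step 2: decoupling the errors.* Fix $u$ with $|u|\le c$. Put $F_j=e^{\langle u,\delta_j\rangle}$, $h_j=\mathbb E[F_j\cdots F_{J-1}\mid Z_j]$ and $h_J=1$. The stages after $j$ use only $Z_{j+1}$ and fresh randomness, so
$$h_j=\mathbb E[F_jh_{j+1}\mid Z_j].$$
The variable $F_jh_{j+1}$ is a function of $Z_j+N_j$ and of $(R_j,U_j)$, and the latter pair is independent of $(Z_j,N_j)$. By (11), $\operatorname{Cov}Z_j\preceq\frac67\operatorname{Cov}(Z_j+N_j)$. Average over $(R_j,U_j)$ and apply (T3), Jensen's inequality and Hölder's inequality:
$$\|h_j\|_2\le\|F_jh_{j+1}\|_{13/7}\le\|F_j\|_{26}\,\|h_{j+1}\|_2 .$$
Consequently $\mathbb E\prod_jF_j\le\prod_j\|F_j\|_{26}$.

Let $\theta=26\langle u,\delta_j\rangle$. Assertion 1 of Lemma 5 gives $\|e^{|\theta|}\|_2\le2$ when $c$ is small. Assertion 2, together with (11) and the operator monotonicity of the square root, gives
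$$\mathbb Ee^\theta\le1+\tfrac12\mathbb E\theta^2e^{|\theta|}\le1+\|\theta\|_4^2\le1+C\langle u,\Lambda_j^{-1/2}P_ju\rangle .$$
On an eigenvector of $\Sigma$ with eigenvalue $\lambda$, the matrix $\sum_j\Lambda_j^{-1/2}P_j$ acts as the geometric sum $\sum_{j:\,2^{-j}\lambda\ge K}(2^{-j}\lambda)^{-1/2}\le1$. Therefore
$$\mathbb E\exp\Big\langle u,\sum_j\delta_j\Big\rangle\le e^{C|u|^2}\qquad(|u|\le c).$$
By (12), this implies $\sum_j(S_j+\nu_j)\approx V$.

*Step 3: the last Gaussian replacement.* The vector $V$ lies in $\operatorname{ran}P_1$ and has covariance $\sum_j\Omega_j+KP_1$. Its Gaussian part $Z_1+\sum N_j$ has covariance $\Gamma_*\succeq\frac14\Lambda_1\succeq P_1$. The remaining part $\sum R_j$ is an independent sum of independent centered vectors of length at most 2, with covariance
$$\tfrac12\sum_j\Omega_j\preceq\tfrac32\Lambda_1\preceq6\Gamma_* .$$
Lemma 5 with $\Gamma=\Gamma_*$ and $Y_i=0$ gives $V\approx N(0,\sum\Omega_j+KP_1)$.

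*Step 4: the omitted parts.* We have $\sum\nu_j\sim N(0,KP_1)$. On the original probability space,
$$S-\sum_j\sum_{i\in\mathcal B_j}P_jX_i=\sum_j\sum_{i\in\mathcal B_j}Q_jX_i .$$
The right side has independent centered summands of length at most 1, and its covariance is at most $3KI$ by (10). So (T2) gives $S\approx\sum S_j$. The same identity for Gaussian summands with covariances $\Sigma_i$ gives $G\approx N(0,\sum\Omega_j)$. Altogether,
$$S\approx\sum S_j\approx\sum(S_j+\nu_j)\approx V\approx N\Big(0,\sum\Omega_j+KP_1\Big)\approx N\Big(0,\sum\Omega_j\Big)\approx G.\qquad\square$$

## 6. Proofs of Theorem 2 and Corollary 3

We use truncation, as in [MS]. If each $U_i$ is a function of $X_i$, write $S[U]=\sum(U_i-\mathbb EU_i)$. For finitely many such sequences, let the $G[U]$ be jointly Gaussian and centered, with the joint covariance of the $S[U]$. A coupling of some of these components extends to all of them by gluing.

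For $2\le p<\infty$,
$$\||S[U]|_p\|_r+\||G[U]|_p\|_r\le C_r\Big(p\sum_i\mathbb E|U_i|_p^2\Big)^{1/2}+C_r\Big(\sum_i\mathbb E|U_i|_p^r\Big)^{1/r}.\tag{13}$$
For $S[U]$ this follows from (T2). For $G[U]$ it follows from the moments of the coordinates and Minkowski's inequality in $\ell_{p/2}$. Put $\ell=\log(e^2d)$. Since $|x|_\infty\le|x|_\ell\le e|x|_\infty$, inequality (13) also holds for the maximum norm, with the factor $p$ replaced by $\ell$.

**Proof of Theorem 2(a).** Let $p<\infty$ and $L=\sum\mathbb E|X_i|^{r-2}|X_i|_p^2>0$. Apply (2) to the centered versions of $X_i\mathbf 1\{|X_i|\le\tau\}$, and apply (13) to $X_i\mathbf 1\{|X_i|>\tau\}$. This gives
$$\||S-G|_p\|_r\le C_r\big(p\,\tau d^{1/p}+(pL\tau^{2-r})^{1/2}+L^{1/r}\big).$$
Take $\tau^r=L/(p\,d^{2/p})$. For the maximum norm, use $p=\ell$. $\square$

**Proof of Theorem 2(b).** For $2\le p<\infty$, use (a) and $|x|^{r-2}|x|_p^2\le|x|^k|x|_p^\gamma$. For $p<2$, use the Euclidean case of (a), the inequalities $|x|\le|x|_p\le d^{1/p-1/2}|x|$, and $r/p-1\le k/p$.

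For $p=\infty$ we need a smaller power of the logarithm than (a) provides. Rescale so that $B_X=\ell^{-k/2}$. We must show that $\||S-G|_\infty\|_r\le C_r$. Note that $\sum\mathbb E|X_i|_r^r\le B_X\le1$, which controls the last term of (13) below. Split $X_i=U^1_i+U_i^2+U_i^3$, where
$$U^1_i=X_i\mathbf 1\{|X_i|\le1/\ell\},\qquad U_i^2=X_i\mathbf 1\{|X_i|>1/\ell,\ |X_i|_\infty\le\ell^{-k}\}.$$
Then
$$\sum\mathbb E|U_i^2|_\infty^2\le\ell^{-k(2-\gamma)}\ell^kB_X\le1/\ell,\qquad\sum\mathbb E|U_i^3|^2\le\ell^{k-2+k\gamma}B_X\le\ell^{2k}.$$
By (13), the contribution of $U^2$ is at most $C_r$.

Let $v_j=\sum_i\mathbb E(U^3_{ij})^2$. Let $\Pi$ be the projection onto the coordinates with $v_j>\ell^{-4k/(r-2)}$. Their number $d'$ is at most $\ell^{C_r}$. Over the other coordinates, $\sum v_j^{r/2}\le1$. The scalar case of (13), raised to the power $r$ and summed over these coordinates, shows that $(I-\Pi)U^3$ contributes at most $C_r$.

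Put $\ell'=\log(e^2\max(d',1))\le C_r\log\ell$. Split $\Pi U_i^3=U_i^4+U_i^5$, where $U_i^4=\Pi U_i^3\mathbf 1\{|X_i|\le1/\ell'\}$. Then
$$\ell'\sum\mathbb E|U_i^5|_\infty^2\le(\ell')^{r-1}B_X\le C_r .$$
So (13) in dimension $d'$ handles $U^5$.

Finally, apply Theorem 1 to the centered versions of $(\ell U_i^1,\ell'U_i^4)\in\mathbb R^{d+d'}$, whose lengths are at most $2\sqrt2$. The errors of $U^1$ and $U^4$ in $L^r(\ell_\infty)$ are then at most $C(r+\ell)/\ell$ and $C(r+\ell')/\ell'$. $\square$

**Proof of Corollary 3.** Couple $S$ and $T$ with their Gaussian counterparts $G_S,G_T$ by Theorem 2, using part (a) when $2\le p<\infty$. Markov's inequality at level $\eta/2$ gives the last term of the bound. If the means and covariances agree, take $G_S=G_T$.

Otherwise let $\sigma=\eta/\phi(t)$, and add independent standard Gaussian noise to form $G_S+\sigma Z$ and $G_T+\sigma Z'$. Interpolate their means and covariances linearly. At an intermediate covariance $A\succeq\sigma^2I$, the derivative of the log-density is centered, with variance
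$$|A^{-1/2}(\mathbb ES-\mathbb ET)|^2+\tfrac12|A^{-1/2}(\operatorname{Cov}S-\operatorname{Cov}T)A^{-1/2}|^2\le4\Delta^\circ(1/\sigma)^2 .$$
Hence the total variation distance between the two smoothed vectors is at most $\Delta^\circ(1/\sigma)$. Couple them maximally and glue. Each of $\sigma|Z|_p$ and $\sigma|Z'|_p$ exceeds $\eta$ with probability at most $e^{-t^2/2}$, and the result follows. $\square$

## 7. Proof of Theorem 4

Constants here may depend on $a,v$ or $D$. We use the factorization norm, as Matoušek, Nikolov and Talwar [MNT] do in discrepancy theory. For a finite matrix $A$, $\gamma_2(A)$ is the least $\kappa$ such that $A_{fx}=\langle w_f,z_x\rangle$ with $|w_f|\le\kappa$ and $|z_x|\le1$. It equals the maximum trace norm of $(\sqrt{\mu_f}A_{fx}\sqrt{Q_x})$ over probability vectors $\mu,Q$ [LSS].

*Step 1: finite classes.* Let $\mathcal F_0\subset\mathcal F$ have $N$ elements. Suppose that the matrix $(f(x))_{f\in\mathcal F_0,\,x\in E}$ has $\gamma_2\le\kappa$ for every finite set $E$. Write $F(x)=(f(x))_{f\in\mathcal F_0}$. The Gram matrix $H$ of the $w_f$ satisfies $H_{ff}\le\kappa^2$, and $F(x)F(x)^{\mathsf T}\preceq H$ for $x\in E$. By compactness, one such $H$ works for all $x$.

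Thus $F=H^{1/2}\Phi$, where $\Phi=H^{-1/2}F$ is measurable and $|\Phi|\le1$. Apply Theorem 1 to $\Phi(\xi_i)-\mathbb E\Phi(\xi_i)$, in the directions $H^{1/2}e_f$, which have length at most $\kappa$. This gives
$$\mathbb E\max_{f\in\mathcal F_0}|S(f)-G(f)|\le C\kappa\log 2N.\tag{14}$$
Extend the coupling to all of $\mathcal F$ by gluing.

*Step 2: discretization.* Assume the covering condition of (a). Let $\bar P$ be the average law of the $\xi_i$, and let $n^{-1/2}\le\rho\le1$. Take $\mathcal F_0$ to be a $\rho$-net in $L^2(\bar P)$ with $N\le a\rho^{-v}$, and let $\pi f$ be a nearest element to $f$. The class $\{f-\pi f\}$ is bounded, has polynomial uniform covering numbers, and has $L^2(\bar P)$ radius at most $\rho$. The standard local maximal inequality (see [CMU, Appendix C.3] for non-identical laws) and Dudley's inequality give
$$\mathbb E\sup_f|S(f)-S(\pi f)|+\mathbb E\sup_f|G(f)-G(\pi f)|\le C(\rho\sqrt{n\log n}+\log n).\tag{15}$$

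*Step 3: part (a).* Let $s_1\ge s_2\ge\cdots$ be the singular values of $(\sqrt{\mu_f}f(x)\sqrt{Q_x})$. Then $\sum s_j^2\le1$. Replacing each $f$ by a nearest element of an $\varepsilon$-net in $L^2(Q)$ gives a matrix of rank at most $a\varepsilon^{-v}$ within Hilbert–Schmidt distance $\varepsilon$. Hence, for $m\ge1$,
$$\sum_{j>m}s_j^2\le Cm^{-2/v},\qquad\sum_{m<j\le2m}s_j\le Cm^{1/2-1/v}.$$
Sum over dyadic $m\le N$. We may take $\kappa=C$ for $v<2$, $\kappa=C\log 2N$ for $v=2$, and $\kappa=CN^{1/2-1/v}$ for $v>2$. Now add (14) and (15) with $\rho=(\log n/n)^{1/\max(v,2)}$.

*Step 4: part (b).* Orthants form a VC class, so Step 2 applies with $\rho=n^{-1/2}$ and $\log 2N\le C\log n$. On each axis, the corners of $\mathcal F_0$ cut the line into at most $N+1$ consecutive intervals. Group these into dyadic blocks, on $L\le C\log n$ levels. Each point lies in at most $L$ blocks, and each relevant half-line is a disjoint union of at most $L$ blocks.

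Consequently each point of $\mathbb R^D$ lies in at most $L^D$ products of blocks, and each orthant of $\mathcal F_0$ is a disjoint union of at most $L^D$ such products. Taking the two incidence vectors as factors shows that $\gamma_2\le L^D$. Add (14) and (15). $\square$

## 8. Sharpness

**Powers of $d$.** Let $h_1,\dots,h_d\in\{\pm1\}^d$ be the rows of a Hadamard matrix. Use each row $m$ times with independent random signs, so that $n=md$ and $M=\sqrt d$. Then $S$ is an integer combination of the $h_j$, while $G=\sum g_jh_j$ with $g_j\sim N(0,m)$. For every coupling and $2\le p\le\infty$,
$$\mathbb E|S-G|_p\ge d^{1/p}\,\mathbb E\operatorname{dist}(g,\mathbb Z^d)\ge c\,d^{1/2+1/p}.$$
This matches the power of $d$ in (2). For $m=1$ and fixed finite $p$, it also matches Theorem 2(a).

**The logarithm.** Let each of the $d$ coordinates be a sum of $m=\lfloor\frac12\log d\rfloor$ independent signs, each sign being a separate summand, so that $M=1$. Then $|S|_\infty\le\frac12\log d$, whereas $\mathbb E|G|_\infty\sim\sqrt{2m\log d}\sim\log d$. So the factor $\log d$ in (2) is necessary. It follows that the factor $q$ in Theorem 1 cannot be replaced by $o(q)$.

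**The exponent in Theorem 4(a).** Let $v>2$, let $n$ be a power of two, and let the $\xi_i$ be uniform on $\{1,\dots,n\}$. View the Hadamard rows of order $n$ as functions, and take $\mathcal F=\{0\}\cup\{n^{-1/v}h_j:j\le n\}$. Its covering numbers are at most $2\varepsilon^{-v}$. The centered cell counts are integers, and their Gaussian counterpart $g$ has coordinate variances $1-1/n$. By orthogonality, every coupling satisfies
$$\mathbb E\sup_f|S(f)-G(f)|\ge n^{-1/v}\,\mathbb E\operatorname{dist}(g,\mathbb Z^n)\ge c\,n^{1/2-1/v}.$$
So the power of $n$ cannot be improved uniformly over such classes.
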